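\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{definition*}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Int}{\mathrm{int}}
\newcommand{\K}{\mathcal{K}}

\begin{document}

\title{Mather's connecting orbits for homeomorphisms of the annulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Birkhoff region of instability of an annulus homeomorphism with non trivial rotation contains a smallest invariant essential annulus, whose two ends are joined by orbits in both directions. No twist, differentiability or recurrence is assumed. For non wandering maps we also join any two compact invariant sets of this annulus, after a canonical enlargement, and we construct orbits that visit a prescribed sequence of such sets.
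\end{abstract}

\maketitle

\section{Introduction}

The following notation is used throughout:
\begin{itemize}
\item $\T=\R/\Z$, and $\A=\T\times[0,1]$ is the closed annulus;
\item $C_0=\T\times\{0\}$ and $C_1=\T\times\{1\}$ are its boundary circles, and $\Int(\A)$ is its interior;
\item $A$ is an open annulus, that is, a surface homeomorphic to $\T\times\R$;
\item $\Sigma=A\sqcup\{S,N\}$ is the sphere obtained by adding the two ends of $A$;
\item $\tilde p_1$ is the horizontal coordinate on the universal covering space of $\A$ or $A$.
\end{itemize}
Disks are topological disks, arcs are simple, and a continuum is a non empty compact connected set. Limits of continua are taken in the Hausdorff topology. A sequence of points or sets \emph{tends to} a compact set $Q$ if it eventually lies in every neighborhood of $Q$. An open annulus contained in $A$ is \emph{essential} if it contains a loop that is not contractible in $A$.

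\medskip
Let $f$ be a homeomorphism of $\A$ or $A$ isotopic to the identity, and fix a lift $\tilde f$. The \emph{forward} and \emph{backward rotation numbers} of a point $z$ are the limits of $(\tilde p_1(\tilde f^n(\tilde z))-\tilde p_1(\tilde z))/n$ as $n\to+\infty$ and $n\to-\infty$, when they exist. On $\A$, the \emph{rotation interval} is the set of integrals of $\tilde p_1\circ\tilde f-\tilde p_1$ with respect to invariant probability measures. On $A$, we extend $f$ to an orientation preserving homeomorphism of $\Sigma$ fixing $S$ and $N$. The map $f$ is \emph{non wandering} if every non empty open set meets one of its forward iterates, and hence infinitely many of them.

\begin{definition*}
The annulus $A$ is a \emph{Birkhoff region of instability} if, for all neighborhoods $V$ of $S$ and $V'$ of $N$, some forward iterate of $V$ meets $V'$ and some forward iterate of $V'$ meets $V$. It is a \emph{Mather region of instability} if there exist $z,z'\in A$ such that
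$$\lim_{n\to-\infty}f^n(z)=\lim_{n\to+\infty}f^n(z')=S,\qquad \lim_{n\to+\infty}f^n(z)=\lim_{n\to-\infty}f^n(z')=N.$$
\end{definition*}

Our main result has a version for each type of annulus.

\begin{theorem}\label{th:closed}
Let $f$ be a homeomorphism of $\A$ isotopic to the identity. Suppose that $\Int(\A)$ is a Birkhoff region of instability and that the rotation interval is not a point. Then there is a smallest invariant essential open annulus $A^*\subset\Int(\A)$. Its frontier meets $C_0$ and $C_1$, and it is a Mather region of instability.
\end{theorem}

\begin{theorem}\label{th:open}
Let $f$ be a homeomorphism of an open annulus $A$ isotopic to the identity. Suppose that $A$ is a Birkhoff region of instability and contains two periodic points with different rotation numbers. Then there is a smallest invariant essential open annulus $A^*\subset A$, and it is a Mather region of instability. The periodic orbits in $A\setminus A^*$ have at most two different rotation numbers.
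\end{theorem}

For non wandering maps, the two ends can be replaced with general invariant sets.

\begin{definition*}
A continuum $X\subset A^*$ is \emph{bounded} if $\bigcup_{n\in\Z}f^n(X)$ has compact closure in $A^*$. A compact invariant set $Q\subset A^*$ is \emph{saturated} if it contains every bounded continuum that it meets. An \emph{admissible set} is either an end of $A^*$ or a non empty saturated compact invariant set. For such a set, $W^s(Q)$ (resp.\ $W^u(Q)$) is the set of points of $A^*\setminus Q$ whose forward (resp.\ backward) orbit tends to $Q$.
\end{definition*}

\begin{theorem}\label{th:shadow}
In Theorem \ref{th:closed} or Theorem \ref{th:open}, suppose moreover that $f$ is non wandering. Then the following holds.
\begin{enumerate}
\item Every compact invariant set $Q_0\subset A^*$ lies in a smallest saturated one $Q$. Each orbit in $Q$ has a lift that stays at bounded distance from a lift of an orbit in $Q_0$.
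\item If $Q$ and $Q'$ are disjoint admissible sets, then $W^u(Q)\cap W^s(Q')\neq\emptyset$.
\item All the sets $W^s(Q)$ and $W^u(Q)$, with $Q$ admissible, have the same closure $Y$ in $A^*$. Each component of $A^*\setminus Y$ is a periodic open disk with compact closure in $A^*$.
\item If $(Q_i)_{i\in\Z}$ are admissible sets and $V_i$ is a neighborhood of $Q_i$, there exist $z\in A^*$ and an increasing sequence of integers $(n_i)_{i\in\Z}$ such that $f^{n_i}(z)\in V_i$ for every $i$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{co:rotation}
Let $f$ be an area preserving homeomorphism of $\A$ isotopic to the identity, with no invariant essential open annulus in $\Int(\A)$ other than $\Int(\A)$ itself. For all $a\neq b$ in the rotation interval, some point has backward rotation number $a$ and forward rotation number $b$.
\end{corollary}

For area preserving twist diffeomorphisms with no invariant graph in $\Int(\A)$, orbits going from each boundary circle to the other were constructed by Mather \cite{M} with a variational method, and by Le Calvez \cite{L1} with a topological one. In \cite[Theorem 4.1]{L3}, Le Calvez extends this to non wandering homeomorphisms that are monotone with respect to a radial foliation. We check in Section \ref{se:mather} that his statement is a particular case of Theorem \ref{th:closed}.

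Without a twist condition, Franks and Le Calvez \cite{FL} studied the regions of instability of generic area preserving diffeomorphisms. For area preserving homeomorphisms, Conejeros and Tal \cite{CT} obtained a ``mixed'' instability property, weaker than Mather's. They also raised the problem of finding conditions under which a Birkhoff region is a Mather region. The closest result to ours, and the strongest we know, is due to Addas-Zanata and Tal \cite{AT}. They prove the conclusion of Theorem \ref{th:closed} for $C^{1+\varepsilon}$ diffeomorphisms of $\A$, using Pesin theory. Theorem \ref{th:closed} removes the regularity assumption. Its form cannot be improved in the two obvious ways: the smooth examples in \cite[Section 1]{AT} show that it fails when the rotation interval is a point, and that $A^*$ cannot be replaced with $\Int(\A)$. Theorem \ref{th:open} requires no extension of $f$ to a boundary. It applies, for instance, to the instability regions detected by the finite criteria of Passeggi and Pir\'an \cite{PP}.

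Theorem \ref{th:shadow} is a counterpart of Mather's theorems on orbits that connect or shadow Aubry--Mather sets \cite{M}; see also Hall \cite{H}. Mather's orbits approach the Aubry--Mather sets themselves, while ours approach saturations. On the other hand, our invariant sets are arbitrary and there is no twist. Some enlargement is unavoidable, since a periodic point inside an invariant disk cannot be approached from outside that disk. For generic diffeomorphisms, results similar to assertion (3) appear in \cite{L1} and \cite{FL}. To our knowledge, Theorem \ref{th:shadow} is new even for smooth maps.

\medskip
As in \cite{L1} and \cite{L3}, connecting orbits are found by intersecting an unstable continuum of one end with a stable continuum of the other. These continua come from a construction of Birkhoff \cite{B}. As in \cite{AT}, the intersection is forced by a barrier made of stable and unstable pieces. The new point is how this barrier is obtained. We puncture $\Sigma$ at two periodic points with different rotation numbers, and we consider a small disk $B$ around $N$. For a suitable power $g$ of $f$, the forward iterates of a disk around $S$ first reach $B\cup g(B)$ in $B$, while its backward iterates first reach it in $g(B)$. Between these two disks, $N$ has turned many times around the punctures. So unstable and stable arcs cannot be parallel. The use of a neighborhood together with its first iterates is inspired by the disjoint pairs of neighborhoods of Passeggi and Tal \cite{PT}. First entry arguments of this kind also appear in Oliveira's work on homoclinic points \cite{O}.

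Section \ref{se:linking} contains the topological estimate and Section \ref{se:birkhoff} builds the barrier. Theorems \ref{th:closed} and \ref{th:open} are proved in Section \ref{se:mather}, and Theorem \ref{th:shadow} and its corollary in Section \ref{se:shadow}. We leave one question open. If $f$ is non wandering and $\Int(\A)$ contains no smaller invariant essential open annulus, is it a Mather region even when the rotation interval is a point? Our method says nothing in this case.

\section{Linking numbers and first contacts}\label{se:linking}

In this section $g$ is an orientation preserving homeomorphism of a sphere $\Sigma$, and $x_0\neq x_1$ are fixed points of $g$. We set $\Sigma'=\Sigma\setminus\{x_0,x_1\}$. Let $\pi:\hat\Sigma\to\Sigma'$ be the universal covering and $T$ a generator of its group of automorphisms. The lifts of $g$ commute with $T$.

\subsection{Inessential sets}

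A subset of $\Sigma'$ is \emph{inessential} if it lies in an open disk of $\Sigma'$. A continuum of $\Sigma'$ that does not separate $x_0$ from $x_1$ is inessential, because it misses an arc joining these points.

A \emph{lift} of a continuum $E\subset\Sigma'$ is a continuum $\hat E$ that $\pi$ maps bijectively onto $E$. The translates $T^j(\hat E)$ then form a partition of $\pi^{-1}(E)$. Inessential continua have lifts. If $E$ has a lift and an arc $\beta\subset\Sigma'$ meets $E$ only at its initial point, then $E\cup\beta$ has a lift. The next fact is classical.

\begin{lemma}\label{le:interval}
Let $E,G\subset\Sigma'$ be arcwise connected continua with lifts $\hat E,\hat G$. Then $J=\{j\in\Z\mid \hat E\cap T^j(\hat G)\neq\emptyset\}$ is an interval of $\Z$.
\end{lemma}

\begin{proof}
Let $a\neq b$ belong to $J$, and take an arc in $\hat E$ from $T^a(\hat G)$ to $T^b(\hat G)$. It passes from one translate of $\hat G$ to a different one finitely many times. So there is a sequence $a=j_0,\dots,j_r=b$ in $J$ such that, for each $i<r$, a subarc joins $T^{j_i}(\hat G)$ to $T^{j_{i+1}}(\hat G)$ and has no interior point in $\pi^{-1}(G)$. The projection is injective on this subarc. Closing its image with an arc of $G$ gives a simple loop that turns $\pm(j_{i+1}-j_i)$ times around the annulus $\Sigma'$. Hence $|j_{i+1}-j_i|\leq1$, and $J$ contains every integer between $a$ and $b$.
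\end{proof}

\subsection{The linking number of two fixed points}

Let $P\neq P'$ be fixed points of $g$ in $\Sigma'$, and let $\hat g$ be the lift of $g$ that fixes the lifts of $P$. Define $\ell(P,P')\in\Z$ by $\hat g(\hat P')=T^{\ell(P,P')}(\hat P')$, where $\hat P'$ is a lift of $P'$. Denote by $\rho_g$ the rotation number for a lift of $g$ in the annulus $\Sigma\setminus\{P,P'\}$. Then
\begin{equation}\label{eq:link}
|\ell(P,P')|=|\rho_g(x_1)-\rho_g(x_0)|.
\end{equation}
To see this, take a path $\delta$ from $P$ to $P'$ in $\Sigma'$ and a path $\gamma$ from $x_0$ to $x_1$ in $\Sigma\setminus\{P,P'\}$. Up to sign, the two sides of \eqref{eq:link} are the algebraic intersection numbers $(g(\delta)-\delta)\wedge\gamma$ and $\delta\wedge(g^{-1}(\gamma)-\gamma)$. These are equal because $g$ preserves the orientation.

\subsection{First contacts}

\begin{proposition}\label{pr:contact}
Let $P,P'$ be as above and $\ell=\ell(P,P')$. Let $B$ be a closed disk containing $P'$ but not $P$, such that $F=B\cup g(B)$ is inessential. Let $E^u,E^s\subset\Sigma'$ be closed disks that contain $P$ and meet $B$, with
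$$E^u\cap g(B)=\emptyset,\qquad E^s\cap g^{-1}(B)=\emptyset.$$
\begin{enumerate}
\item If $E^u\cup E^s\cup g(E^s)$ is inessential, then $|\ell|\leq2$.
\item Let $O$ be a closed disk containing $P$ and disjoint from $F$, such that $O\cup E^u$ and $O\cup E^s\cup g(E^s)$ are inessential. Let $Z_1,\dots,Z_r\subset\Sigma$, $r\geq1$, be continua that meet both $O$ and $B$. If any two consecutive terms of the sequence
$$E^u,\ Z_1,\ \dots,\ Z_r,\ E^s\cup g(E^s)$$
are disjoint, then $|\ell|\leq 2r+2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose arcs $\alpha\subset E^u$ and $\lambda\subset E^s$ that start at $P$ and meet $B$ exactly at their final point, and set $\lambda'=g(\lambda)$. The arc $\alpha$ misses $g(B)$. The arc $\lambda'$ misses $B$ and meets $g(B)$ exactly at its final point. So $\alpha$ and $\lambda'$ meet $F$ exactly at their final point.

Fix lifts $\hat P$ and $\hat P'\in\hat B\subset\hat F$. The \emph{index} of an arc from $P$ to $F$ is the integer $j$ such that its lift starting at $\hat P$ ends in $T^j(\hat F)$. Let $a$ and $b$ be the indices of $\alpha$ and $\lambda$. The set $\hat g(\hat B)$ is a lift of $g(B)$ containing $T^\ell(\hat P')$, so it lies in $T^\ell(\hat F)$. Therefore $\lambda'$ has index $b+\ell$.

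To prove (1), apply Lemma \ref{le:interval} to the pairs $(\alpha\cup\lambda,B)$ and $(\alpha\cup\lambda',F)$. The sets $\{a,b\}$ and $\{a,b+\ell\}$ are intervals, so $|\ell|\leq2$.

To prove (2), let $\hat O$ be the lift of $O$ containing $\hat P$. Define the index of an arc from $O$ to $F$ by lifting its initial point to $\hat O$. A connected open set stays arcwise connected when two points are removed. So, in a small connected neighborhood of each $Z_i$, we can choose an arc $\beta_i\subset\Sigma'$ from $O$ to $B$, in such a way that consecutive terms of $\alpha,\beta_1,\dots,\beta_r,\lambda\cup\lambda'$ are disjoint. After shortening $\beta_i$, it meets $O$ only at its initial point.

For $G=B$ or $G=F$, let $\beta_i^G$ be the part of $\beta_i$ that goes up to its first point in $G$. Consider the two sequences
$$\alpha,\ \beta_1^B,\dots,\beta_r^B,\ \lambda\qquad\text{and}\qquad \alpha,\ \beta_1^F,\dots,\beta_r^F,\ \lambda'.$$
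In each of them, the union of $O$ with two consecutive arcs has a lift, and it meets the corresponding set $G$ only at the two final points. By Lemma \ref{le:interval}, the indices of consecutive arcs differ by at most $1$. We obtain $|a-b|\leq r+1$ and $|a-b-\ell|\leq r+1$, whence $|\ell|\leq2r+2$.
\end{proof}

\section{Birkhoff continua}\label{se:birkhoff}

We will use the following generalizations of the Poincar\'e--Birkhoff Theorem. Assertion (1) goes back to Ker\'ekj\'art\'o \cite{K}; see \cite{G} and the introduction of \cite{AT}. For (2), see \cite[Section 9]{L2}.

\begin{theorem}\label{th:pb}
Let $f$ be a homeomorphism of an annulus, isotopic to the identity, such that every non contractible simple loop meets its image.
\begin{enumerate}
\item If the annulus is closed, every rational number in the interior of the rotation interval is the rotation number of a periodic orbit.
\item If the annulus is open, the same is true of every rational number lying between the rotation numbers of two periodic orbits.
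\end{enumerate}
\end{theorem}

The hypothesis on loops holds in a Birkhoff region of instability. Indeed, one side of a loop disjoint from its image would be a forward invariant neighborhood of an end. Note also that a Birkhoff region for $f$ is a Birkhoff region for every $f^q$, $q\geq1$. This follows by applying the definition to $\bigcap_{0\leq j<q}f^j(V)$ in place of $V$, and likewise for $V'$.

\medskip
In the rest of this section, $f$ satisfies the hypotheses of Theorem \ref{th:open}. Let $\K_S$ be the family of invariant continua of $\Sigma$ that contain $S$ and not $N$. Define $\K_N$ symmetrically. These families are stable under finite unions. If a continuum is invariant by $f^q$ and contains $S$ but not $N$, the union of its images by the powers of $f$ belongs to $\K_S$. For $X\in\K_S$, the component $U(X)$ of $\Sigma\setminus X$ containing $N$ is an invariant open disk, and $\Sigma\setminus U(X)\in\K_S$.

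The purpose of this section is to construct the barrier described in the next statement.

\begin{theorem}\label{th:barrier}
There exist a power $g=f^q$ with $q\geq1$, disjoint closed disks $O$ and $B$ that are neighborhoods of $S$ and $N$ respectively, and continua $\Lambda^u,\Lambda^s$ containing $S$, with the following properties.
\begin{enumerate}
\item The sequences $(g^{-n}(\Lambda^u))_{n\geq0}$ and $(g^n(\Lambda^s))_{n\geq0}$ tend to a member of $\K_S$.
\item If $1\leq r\leq4$ and $Z_1,\dots,Z_r$ are continua that meet both $O$ and $B$, then two consecutive terms of the sequence $\Lambda^u,Z_1,\dots,Z_r,\Lambda^s$ intersect.
\end{enumerate}
In particular, every continuum that meets $O$ and $B$ meets $\Lambda^u\cup\Lambda^s$.
\end{theorem}

\begin{proof}
We first look for two periodic points that avoid all the members of $\K_S$ and $\K_N$.

\begin{lemma}\label{le:periodic}
All the periodic points of $A$ that lie in members of $\K_S$ have the same rotation number. The same holds for $\K_N$.
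\end{lemma}

\begin{proof}
Otherwise some $X\in\K_S$ contains periodic points $x_0,x_1\in A$ with different rotation numbers. By \eqref{eq:link}, some power $g$ of $f$ fixes them and satisfies $|\ell(N,S)|\geq3$. Note that $U(X)$ is an invariant open disk of $\Sigma'=\Sigma\setminus\{x_0,x_1\}$.

Choose a closed disk $D\subset U(X)$ that is a neighborhood of $N$. Choose a closed disk $B$, disjoint from $D$, that is a neighborhood of $S$ so small that $B\cup g(B)$ is inessential. Since $A$ is a Birkhoff region for $g$, there are smallest integers $n,m\geq1$ such that $E^u=g^n(D)$ and $E^s=g^{-m}(D)$ meet $B$. By minimality, $E^u$ misses $g(B)$ and $E^s$ misses $g^{-1}(B)$. The set $E^u\cup E^s\cup g(E^s)$ lies in $U(X)$, so it is inessential. This contradicts Proposition \ref{pr:contact}(1), applied with $P=N$ and $P'=S$.
\end{proof}

By Theorem \ref{th:pb}, the periodic points of $A$ have infinitely many rotation numbers. We fix periodic points $x_0,x_1$ whose rotation numbers are distinct, and different from the (at most two) values given by Lemma \ref{le:periodic}. Then we fix a power $g=f^q$ that fixes $x_0$ and $x_1$ and satisfies
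$$|\ell|\geq11,\qquad\text{where }\ell=\ell(S,N).$$
If $X\in\K_S$, neither $x_0$ nor $x_1$ lies in $\Sigma\setminus U(X)\in\K_S$. So $X$ does not separate these points, and it is inessential in $\Sigma'$. The members of $\K_N$ are inessential for the same reason.

\begin{lemma}\label{le:disjoint}
Every $X\in\K_S$ is disjoint from every $X'\in\K_N$.
\end{lemma}

\begin{proof}
Let $\hat X,\hat X'$ be lifts, and let $\hat g$ be the lift of $g$ fixing the lifts of $S$. Then $\hat g(\hat X)=\hat X$ and $\hat g(\hat X')=T^\ell(\hat X')$. The set of integers $j$ such that $\hat X$ meets $T^j(\hat X')$ is finite by compactness, and it is invariant by $j\mapsto j+\ell$. So it is empty.
\end{proof}

Let $B$ be a closed disk that is a neighborhood of $N$ and does not contain $S$, and set $V=\Sigma\setminus\Int(B)$. Let $\Lambda^u$ and $\Lambda^s$ be the components containing $S$ of the sets $\bigcap_{j\geq1}g^j(V)$ and $\bigcap_{j\geq1}g^{-j}(V)$ respectively. They do not contain $N$, and
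$$g^{-1}(\Lambda^u)\subset\Lambda^u,\qquad g(\Lambda^s)\subset\Lambda^s.$$

\begin{lemma}\label{le:birkhoff}
The continua $\Lambda^u$ and $\Lambda^s$ are inessential, meet $B$, and satisfy assertion {\rm(1)} of Theorem \ref{th:barrier}. Moreover:
\begin{itemize}
\item every neighborhood of $\Lambda^u$ contains a closed disk $E^u$ that contains $S$, meets $B$ and misses $g(B)$;
\item every neighborhood of $\Lambda^s$ contains a closed disk $E^s$ that contains $S$, meets $B$ and misses $g^{-1}(B)$.
\end{itemize}
\end{lemma}

\begin{proof}
We treat $\Lambda^u$; for $\Lambda^s$, replace $g$ with $g^{-1}$. The continua $g^{-n}(\Lambda^u)$ decrease to a $g$-invariant continuum that contains $S$ and not $N$. This continuum lies in a member of $\K_S$, hence in an open disk $\Delta\subset\Sigma'$. For large $n$ we get $\Lambda^u\subset g^n(\Delta)$, so $\Lambda^u$ is inessential.

Let $\Omega$ be a neighborhood of $\Lambda^u$, and let $L_n$ be the component containing $S$ of $\bigcap_{1\leq j\leq n}g^j(V)$. The continua $L_n$ decrease to $\Lambda^u$, so $L_{n_0}\subset\Omega$ for some $n_0$. Choose a closed disk $D$ that is a neighborhood of $S$, so small that $g^j(D)\cap B=\emptyset$ for $0\leq j\leq n_0$. Since $A$ is a Birkhoff region for $g$, there is a smallest $n>n_0$ such that $E^u=g^n(D)$ meets $B$. This disk contains $S$, misses $g(B)$, and lies in $L_n\subset\Omega$. As $\Omega$ is arbitrary and $B$ is closed, $\Lambda^u$ meets $B$.
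\end{proof}

Now fix $B$ so small that $B\cup g(B)$ is inessential. Choose open disks $\Delta^u,\Delta^s\subset\Sigma'$ containing $\Lambda^u$ and $\Lambda^s$ respectively. Let $O\subset\Delta^u\cap\Delta^s$ be a closed disk that is a neighborhood of $S$ and misses $B\cup g(B)$.

Suppose that $Z_1,\dots,Z_r$ contradict assertion (2). The open set $\Delta^u\setminus Z_1$ contains $\Lambda^u$. The open set $\Delta^s\setminus Z_r$ contains $\Lambda^s$, and therefore also $g(\Lambda^s)$. Lemma \ref{le:birkhoff} provides disks $E^u$ and $E^s$ such that
$$E^u\subset\Delta^u\setminus Z_1,\qquad E^s\cup g(E^s)\subset\Delta^s\setminus Z_r.$$
Proposition \ref{pr:contact}(2), with $P=S$ and $P'=N$, gives $|\ell|\leq2r+2\leq10$. This contradicts the choice of $g$.
\end{proof}

\begin{remark*}
Theorem \ref{th:barrier} plays the role of the closed curve made of invariant manifolds of a hyperbolic saddle in \cite[Theorem 2]{AT}. Constraints on the rotation of invariant continua, in the spirit of Lemma \ref{le:periodic}, can be found in \cite{PT}.
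\end{remark*}

\section{Mather's theorem}\label{se:mather}

We now deduce the two versions of the main result, keeping the notation of Section \ref{se:birkhoff}.

\begin{proof}[Proof of Theorem \ref{th:open}]
No $X\in\K_N$ meets $O$. Otherwise $X$, which contains $N\in B$, would meet $\Lambda^u\cup\Lambda^s$ by Theorem \ref{th:barrier}. Being closed and invariant, it would then meet a member of $\K_S$, contrary to Lemma \ref{le:disjoint}. So the closure $K_N$ of the union of the members of $\K_N$ does not contain $S$. It is therefore the largest member of $\K_N$. The hypotheses are symmetric in $S$ and $N$, so $\K_S$ also has a largest member $K_S$.

By Lemma \ref{le:disjoint}, $K_S\cap K_N=\emptyset$. By maximality, $K_S=\Sigma\setminus U(K_S)$, so $K_S$ does not separate $\Sigma$; neither does $K_N$. Consequently
$$A^*=\Sigma\setminus(K_S\cup K_N)$$
is an invariant essential open annulus. The complement in $\Sigma$ of any invariant essential open annulus has two components, one in $\K_S$ and one in $\K_N$. Hence $A^*$ is the smallest such annulus. The statement on periodic orbits is Lemma \ref{le:periodic}.

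Apply Lemma \ref{le:birkhoff} with $S$ and $N$ exchanged and with $O$ in place of $B$. We get continua $\Theta^u$ and $\Theta^s$ that contain $N$ and meet $O$, such that $g^{-n}(\Theta^u)$ and $g^n(\Theta^s)$ tend to $K_N$ as $n\to+\infty$. Since $g^{-n}(\Lambda^u)$ and $g^n(\Lambda^s)$ tend to $K_S$, we have
\begin{equation}\label{eq:disjoint}
\Theta^s\cap\Lambda^s=\emptyset,\qquad\Theta^u\cap\Lambda^u=\emptyset.
\end{equation}
By Theorem \ref{th:barrier}, there exist $z\in\Theta^s\cap\Lambda^u$ and $z'\in\Theta^u\cap\Lambda^s$.

The sets $K_S$ and $K_N$ are invariant by $f$, so an orbit of $g$ tends to one of them if and only if the corresponding orbit of $f$ does. Thus the orbit of $z$ tends to $K_S$ in the past and to $K_N$ in the future, and the orbit of $z'$ does the opposite. Neither point can lie in $K_S\cup K_N$. These two orbits join the ends of $A^*$ in both directions.
\end{proof}

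\begin{proof}[Proof of Theorem \ref{th:closed}]
Theorem \ref{th:pb} gives periodic orbits with infinitely many rotation numbers. At most two of these numbers occur on $C_0\cup C_1$. So Theorem \ref{th:open} applies to $A=\Int(\A)$. If the frontier of $A^*$ missed $C_0$, a connected neighborhood of $S$ would lie in $K_S\cup K_N$, hence in $K_S$. Its orbit would avoid a neighborhood of $N$, which is impossible in a Birkhoff region. The same argument applies to $C_1$.
\end{proof}

\begin{corollary}\label{co:minimal}
Let $f$ be a non wandering homeomorphism of $\A$ isotopic to the identity, whose rotation interval is not a point. Suppose that $\Int(\A)$ contains no smaller invariant essential open annulus. Then $\Int(\A)$ is a Mather region of instability.
\end{corollary}

\begin{proof}
By Theorem \ref{th:closed}, it suffices to show that it is a Birkhoff region. Let $V\ni S$ and $V'\ni N$ be open disks. The closure $X$ of $\bigcup_{n\in\Z}f^n(V)$ contains $N$, for otherwise $U(X)\setminus\{N\}$ would be a smaller invariant essential annulus. So $V\cap f^{-n}(V')\neq\emptyset$ for some $n\in\Z$. This open set meets its image by $f^k$ for some $k>|n|$. Then $f^{k+n}(V)$ meets $V'$, and $f^{k-n}(V')$ meets $V$.
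\end{proof}

\begin{remark*}
Let us check that Corollary \ref{co:minimal} contains \cite[Theorem 4.1]{L3}, using the terminology of that paper. There $f$ is non wandering and $\mathcal F$-monotone, and $C_0,C_1$ are the only invariant essential loops transverse to $\mathcal F$. By \cite[Theorem 3.1]{L3}, every invariant lower or upper annulus is bounded by such a loop. So $\Int(\A)$ contains no smaller invariant essential annulus. It remains to see that the lifted boundary maps $h_0,h_1$ have different rotation numbers.

We may assume that $\mathcal F$ is vertical and that $f$ is $\mathcal F$-increasing. Then so is $f^k$ for $k\geq1$ \cite[Proposition 2.2]{L3}. Consider the couples $(\tilde z,\tilde z')$ such that only $\tilde z$ lies on $\tilde C_0$, or only $\tilde z'$ lies on $\tilde C_1$. Their abstract angle is never $\dot2$, so it lifts to $\{-1,0,1\}$. It equals $0$ when the two points are on a vertical, and monotonicity forces it to equal $1$ for their images by $\tilde f^k$. This means that
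$$h_1^k(x)<\tilde p_1(\tilde f^k(x,y))\ \text{ if }y<1,\qquad \tilde p_1(\tilde f^k(x,y))<h_0^k(x)\ \text{ if }y>0.$$
In particular $h_1<h_0$. If the two rotation numbers were equal, their common value would therefore be a rational number $p/k$. There would exist $a-1<b<a$ with $h_0^k(a)=a+p$ and $h_1^k(b)=b+p$. By the inequalities above, $\tilde f^k-(p,0)$ would send $[b,a]\times[0,1]$ onto a proper subset of itself. This is impossible, because the powers of a non wandering homeomorphism of $\A$ are non wandering.
\end{remark*}

\section{Connecting and shadowing invariant sets}\label{se:shadow}

This last section is devoted to Theorem \ref{th:shadow} and Corollary \ref{co:rotation}.

\begin{proof}[Proof of Theorem \ref{th:shadow}]
The annulus $A^*$ is a Mather region, hence a Birkhoff region, and it contains $x_0$ and $x_1$. So we may replace $A$ with $A^*$ and assume that $K_S=\{S\}$ and $K_N=\{N\}$. Let $g,O,B,\Lambda^u,\Lambda^s,\Theta^u,\Theta^s$ be the objects of Sections \ref{se:birkhoff} and \ref{se:mather} for this annulus. Closures are now taken in $\Sigma$. Say that a continuum is \emph{crossing} if it meets $\Int(O)$ and $\Int(B)$.

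Since $\K_S$ and $\K_N$ are trivial, we have the following property.
\begin{itemize}
\item[$(*)$] If a continuum $X$ contains one end and is not a point, then the closure of $\bigcup_{j\in\Z}g^j(X)$ contains the other end. In particular, some $g^j(X)$ is crossing.
\end{itemize}

\medskip
\emph{Proof of {\rm(1)}.} Let $Q$ be the union of the bounded continua that meet $Q_0$. This set is invariant and contains $Q_0$. A bounded continuum misses $\Lambda^u\cup\Lambda^s$, so by Theorem \ref{th:barrier} it is not crossing, and neither are its iterates. If $\overline Q$ contained an end, a sequence of bounded continua meeting $Q_0$ would converge to a continuum containing this end and meeting $Q_0$. By $(*)$, an iterate of the limit would be crossing. So would the same iterate of a term of the sequence, a contradiction.

Thus $\overline Q$ is a compact invariant subset of $A$. It follows that a limit of bounded continua meeting $Q_0$ is again such a continuum, so $Q$ is compact. It is saturated, because the union of two intersecting bounded continua is bounded. It lies in every saturated set containing $Q_0$.

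Since $A$ is a Birkhoff region, $Q$ does not separate $S$ from $N$. So it misses an arc joining them. In the universal covering space of $A$, the continua of $Q$ lift between consecutive lifts of this arc, and their lifts have uniformly bounded diameter. Applying this to the iterates of a bounded continuum that joins $z\in Q$ to $Q_0$ completes the proof of (1).

\medskip
A \emph{$u$-continuum} is a crossing continuum that misses at least one of $\Lambda^u$ and $\Theta^u$. An \emph{$s$-continuum} is a crossing continuum that misses at least one of $\Lambda^s$ and $\Theta^s$. Both conditions are open in the Hausdorff topology.

\begin{lemma}\label{le:us}
Every $u$-continuum $Z$ meets every $s$-continuum $Z'$.
\end{lemma}

\begin{proof}
Suppose not, and consider the sequence $\Lambda^u,\Theta^u,Z,Z',\Theta^s,\Lambda^s$. Delete $\Theta^u$ if $Z$ misses $\Lambda^u$, and delete $\Theta^s$ if $Z'$ misses $\Lambda^s$. By \eqref{eq:disjoint}, consecutive terms of the remaining sequence are disjoint. This contradicts Theorem \ref{th:barrier}.
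\end{proof}

\begin{lemma}\label{le:grow}
Let $Q$ be admissible. Let $z\in\Sigma\setminus\Int(Q)$ be a point whose forward orbit tends to $Q$, and let $W$ be a neighborhood of $z$. There is a sequence of continua $Z_k$, each contained in an iterate of $W$ by $g$, that converges to a $u$-continuum $Z$. Moreover $Z$ meets $Q$, and $g^{-n}(Z)$ tends to $Q$ as $n\to+\infty$.
\end{lemma}

\begin{proof}
Choose a compact neighborhood $V$ of $Q$ that contains no end outside $Q$. Every continuum that meets $Q$ and whose full $g$-orbit lies in $V$ is contained in $Q$. This follows from saturation if $Q\subset A$, and from $(*)$ if $Q$ is an end.

For $k\geq1$, let $D_k\subset g^k(W)$ be a closed disk that is a neighborhood of $g^k(z)$ and has diameter at most $1/k$. It is not contained in $Q$. We claim that some $g^n(D_k)$, $n\geq0$, is not contained in $V$. Otherwise every limit of a subsequence of $(g^n(D_k))_{n\geq0}$ meets $Q$ and has its full orbit in $V$, so it lies in $Q$. Then $f^n(D_k)$ tends to $Q$. An open subset of $D_k$ whose closure misses $Q$ meets only finitely many of its forward iterates, which is impossible since $f$ is non wandering.

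Let $n_k\geq0$ be the smallest integer such that $g^{n_k}(D_k)\not\subset V$. Since $D_k$ tends to the invariant set $Q$, we have $n_k\to+\infty$. After extraction, $g^{n_k}(D_k)$ converges to a continuum $X$. This continuum meets $Q$, is not contained in $\Int(V)$, and satisfies $g^{-n}(X)\subset V$ for all $n\geq1$. Every limit of a subsequence of $(g^{-n}(X))_{n\geq0}$ meets $Q$ and has its full orbit in $V$. Hence $g^{-n}(X)$ tends to $Q$.

Some iterate $g^j(X)$ is crossing. If $Q$ is an end, this is $(*)$. If $Q\subset A$, then $X$ is not bounded, because it meets $Q$ and is not contained in it. So a limit of iterates of $X$ contains an end and meets $Q$. By $(*)$, an iterate of this limit is crossing, and therefore so is an iterate of $X$.

Set $Z=g^j(X)$ and $Z_k=g^{n_k+j}(D_k)$. The backward iterates of $Z$ tend to $Q$. So $Z$ misses $\Lambda^u$ if $Q\neq\{S\}$, and it misses $\Theta^u$ if $Q=\{S\}$.
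\end{proof}

Reversing time gives the analogous lemma for $s$-continua. Apply both lemmas to a point of the frontier $\partial Q$. For every admissible $Q$ we obtain a $u$-continuum $Z^u_Q$ and an $s$-continuum $Z^s_Q$ that meet $Q$ and tend to $Q$ in the past and in the future respectively.

\medskip
\emph{Proof of {\rm(2)}.} By Lemma \ref{le:us}, $Z^u_Q$ meets $Z^s_{Q'}$. Since $Q\cap Q'=\emptyset$, a common point is not an end and is not in $Q\cup Q'$. So it belongs to $W^u(Q)\cap W^s(Q')$.

\medskip
\emph{Proof of {\rm(3)}.} Let $Y^s$ be the closure of $\bigcup_{n\in\Z}g^n(Z^s_{\{N\}})$. It is a continuum that contains $N$, and it contains $S$ by $(*)$. We show that, for every admissible $Q$,
\begin{equation}\label{eq:closure}
\partial Q\subset Y^s=\overline{W^s(Q)}.
\end{equation}
Let $z\in W^s(Q)\cup\partial Q$ and let $W$ be a neighborhood of $z$. The continua $Z_k$ of Lemma \ref{le:grow} are $u$-continua for large $k$, so they meet $Z^s_{\{N\}}$. Hence $W$ meets $Y^s$, and $z\in Y^s$.

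It remains to see that $Y^s\subset\overline{W^s(Q)}$. This is clear if $Q=\{N\}$. Otherwise, let $z$ belong to an iterate of $Z^s_{\{N\}}$, and let $W$ be a neighborhood of $z$. Apply Lemma \ref{le:grow} to the admissible set $\{N\}$. The limit $Z$ tends to $N$ in the past, so it misses $Q$. For large $k$, the continuum $Z_k$ is therefore a $u$-continuum that misses $Q$, and it meets $Z^s_Q$ by Lemma \ref{le:us}. So $W$ meets $W^s(Q)$. This proves \eqref{eq:closure}.

In the same way, there is a continuum $Y^u$ containing both ends such that $\partial Q\subset Y^u=\overline{W^u(Q)}$ for every admissible $Q$. Both $Y^s$ and $Y^u$ are invariant by $f$.

Let $U$ be a component of $\Sigma\setminus Y^u$. It is an open disk contained in $A$. Since $f$ is non wandering, $U$ is periodic, and its first return map is a non wandering orientation preserving homeomorphism of a plane. By Brouwer's theory \cite{Br}, such a homeomorphism has a fixed point. So $U$ contains a periodic point of $f$. Let $Q$ be the smallest saturated set containing its orbit. The connected set $U$ meets $Q$ and misses $\partial Q\subset Y^u$, so $U\subset Q$. In particular $U$ has compact closure in $A$ and misses $W^s(\{N\})$. Being open, it misses $Y^s$.

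We have shown that $Y^s\subset Y^u$. The opposite inclusion follows by reversing time. Assertion (3) holds with $Y=Y^s\cap A$.

\medskip
\emph{Proof of {\rm(4)}.} For $i\in\Z$ and $m\geq0$, consider the set of points $z\in Y$ such that $f^n(z)\in\Int(V_i)$ for some $n\geq m$. It is open in $Y$, and it is dense because it contains $W^s(Q_i)$. The same holds with $n\leq-m$, using $W^u(Q_i)$. The space $Y$ is non empty and locally compact. By Baire's Theorem, some $z\in Y$ visits each $V_i$ at arbitrarily large positive and negative times. The integers $n_i$ can then be chosen inductively, starting from $n_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:rotation}]
The map is non wandering. By Corollary \ref{co:minimal}, Theorem \ref{th:shadow} applies with $A^*=\Int(\A)$. Conejeros and Tal \cite{CT} proved that, for an area preserving homeomorphism of $\A$ isotopic to the identity and any $c$ in its rotation interval, there is a non empty compact invariant set all of whose points have rotation number $c$.

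If $c$ is the rotation number of $C_0$ or $C_1$, let $Q_c$ be the corresponding end. Otherwise the set given by \cite{CT} lies in $\Int(\A)$, and we let $Q_c$ be the smallest saturated set containing it. By Theorem \ref{th:shadow}(1), all the points of $Q_c$ have rotation number $c$. In both cases, every invariant probability measure carried by $Q_c$ (or by the corresponding boundary circle) has mean displacement $c$. So a half-orbit that tends to $Q_c$ has rotation number $c$. The sets $Q_a$ and $Q_b$ are disjoint, and Theorem \ref{th:shadow}(2) provides the required point.
\end{proof}

\end{document}
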